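\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\gG}{\mathbf{G}}
\newcommand{\gH}{\mathbf{H}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gT}{\mathbf{T}}
\newcommand{\gGa}{\boldsymbol{\Gamma}}
\newcommand{\gmu}{\boldsymbol{\mu}}
\newcommand{\gGm}{\mathbf{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\DeclareMathOperator{\gAut}{\mathbf{Aut}}
\DeclareMathOperator{\gStr}{\mathbf{Str}}
\DeclareMathOperator{\gSpin}{\mathbf{Spin}}
\DeclareMathOperator{\gPGO}{\mathbf{PGO}}
\DeclareMathOperator{\gPGL}{\mathbf{PGL}}
\DeclareMathOperator{\gGL}{\mathbf{GL}}
\DeclareMathOperator{\gU}{\mathbf{U}}
\DeclareMathOperator{\gSU}{\mathbf{SU}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
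\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\title[Stable rationality of groups of type $\mathrm F_4$]{Trialitarian
automorphisms and stable rationality of groups of type $\mathrm F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every algebraic group of type $\mathrm F_4$ over a field of characteristic
different from $2$ and $3$ is shown to be stably rational, hence $R$-trivial.
The same holds for the simply connected and the adjoint groups with trivial
Tits algebras of type $\mathrm D_4$, trialitarian forms included, or of inner
type $\mathrm E_6$. The proof parametrizes a coset of outer automorphisms of a
group of type $\mathrm D_4$: a generic element of this coset singles out a
$9$-dimensional subalgebra of an Albert algebra.
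\end{abstract}

\maketitle

\section{Introduction}

The algebraic groups of type $\mathrm F_4$ over a field $F$ are the
automorphism groups of Albert algebras $J$. If $J$ is split, the Bruhat
decomposition shows that $\gAut(J)$ is a rational variety. If $J$ is a division
algebra the group is anisotropic, and it has been an open problem to decide
whether it is stably rational, or even $R$-trivial. Semisimple groups without
these properties do exist, for instance in type $\mathrm D$, see \cite{Me2}. We
settle the problem in characteristic different from $2$ and $3$:
\emph{every group of type $\mathrm F_4$ is stably rational}
(Theorem~\ref{thm:F4}).

The automorphisms of $J$ that fix a cubic \'etale subalgebra $L$ pointwise form
a group of type $\mathrm D_4$, and the difficulty lies in these subgroups. A
generic element of $\gSpin_8$ fixes no nonzero vector in any of the three
$8$-dimensional representations, so the usual reduction to the stabilizer of a
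vector stops there. Duality suggests a way out. The outer automorphisms of
$\gPGL_n$, $n\geq3$, are the nonsingular bilinear forms up to scalars. They form a
variety isomorphic to $\gPGL_n$, but for $n$ odd a generic form has something
that a generic matrix lacks: a distinguished line, the radical of its
alternating part.

We use triality in the same way. Chernousov, Knus and Tignol \cite{CKT} describe
the outer automorphisms of order $3$ of an adjoint group of type $\mathrm D_4$
by symmetric compositions, and show how to move inside a coset of outer
automorphisms by twisting the product. We also consider this coset,
but study its generic element instead of its elements of order $3$. The cube of
this element has a distinguished eigenspace, which is a $9$-dimensional
subalgebra of $J$, and this leads to a parametrization of the coset. Such a coset
is defined over $F$ only when $L$ is cyclic, so we compare different cubic
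subalgebras inside the structure group of $J$. Along the way we find that the
simply connected and the adjoint groups of type $\mathrm D_4$ with trivial Tits
algebras are stably rational (Theorem~\ref{thm:D4}), and that the adjoint
groups of inner type $\mathrm E_6$ with trivial Tits algebras are rational
(Theorem~\ref{thm:Str}).

To our knowledge, $R$-triviality of $\gAut(J)$ for division algebras was known
only in special cases: for first Tits constructions by Alsaody, Chernousov and
Pianzola \cite{ACP2}, and for certain classes of Albert algebras by Thakur
\cite{Th3}. The structure group of $J$ is $R$-trivial by the solution of the
Tits--Weiss conjecture in \cite{ACP1} and \cite{Th2}. Our proof does not use
these results, but it owes much to them: cyclic cubic subfields, outer
automorphisms as in Garibaldi--Petersson \cite{GP}, and stabilizers of
$9$-dimensional subalgebras are already tools of that circle of work. The passage to
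generic stabilizers follows Chernousov and Platonov \cite{CP}. We do not decide
whether groups of type $\mathrm F_4$ are rational, and we do not treat
characteristics $2$ and $3$.

\medskip

From now on $F$ has characteristic different from $2$ and $3$, and $F_s$ is a
separable closure. We also assume that $F$ is infinite: over a finite field,
simply connected and adjoint groups are quasi-split, hence rational.

\section{Rational varieties}

We write $X\approx Y$ when two integral varieties are birational over $F$. The
variety $X$ is \emph{stably rational} if $X\times\Aff^m$ is rational for some $m$. A
connected linear group $\gG$ is \emph{$R$-trivial} if for every field $E\supset F$
each point of $\gG(E)$ is joined to $1$ by a rational curve over $E$. Stably
rational groups are $R$-trivial, see \cite[\S1]{Me2}.

The following standard facts will be used without further mention.
\begin{enumerate}
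\item If $Y\to Z$ is a torsor under a smooth connected group $\gG$ and has a point
over $F(Z)$, then $Y\approx\gG\times Z$. By Hilbert's Theorem~90 such a point
always exists if $\gG$ is a quasi-trivial torus.
\item A projective homogeneous variety under a reductive group $\gG$ is rational if
it has a rational point, and its rational points form one orbit of $\gG(F)$
\cite[\S\S20, 21]{Bo}. Weil restrictions of rational varieties are rational.
\item Connected reductive groups of rank at most $2$ are rational, because
varieties of maximal tori and tori of dimension at most $2$ are rational
\cite{Vo}.
\end{enumerate}

The next lemma is a form of the method of \cite{CP}.

\begin{lemma}\label{lem:inc}
Let $P$ be an integral variety, $W$ and $W'$ finite-dimensional vector spaces,
and $\theta\colon P\to\Hom(W,W')$ a morphism. Let $\eta$ be the generic vector of
$W$, and let $P_\eta\subset P_{F(W)}$ be an integral subvariety such that
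$\theta(g)\eta=0$ for all $g$ in $P_\eta$. Put
\[
r=\dim W+\dim P_\eta-\dim P.
\]
If $\dim\Ker\theta(g)\leq r$ for some geometric point $g$ of $P_\eta$, then the
function field of $P_\eta$ is purely transcendental of degree $r$ over $F(P)$.
\end{lemma}

\begin{proof}
The closure $I$ of $P_\eta$ in $P\times W$ is integral of dimension $\dim P+r$. It has
the same function field as $P_\eta$, and $\theta(g)x=0$ for $(g,x)$ in $I$. The
condition $\dim\Ker\theta(g)\le r$ defines an open set $U\subset P$, and
$I\cap(U\times W)$ is not empty. Its fibers over $U$ have dimension at most $r$,
so it dominates $P$. The generic fiber is then a closed subvariety of dimension
$r$ in an affine space of dimension at most $r$ over $F(P)$. Hence it is this
affine space.
\end{proof}

\section{Similarities of Albert algebras}

Our references for Albert algebras are \cite[Ch.~IX]{KMRT} and \cite{SV}. Let $J$
be an Albert algebra with norm $N$, trace form $T$, adjoint $x\mapsto x^\#$ and
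cross product $x\times y=(x+y)^\#-x^\#-y^\#$, so that
\[
N(x+y)=N(x)+T(x^\#,y)+T(x,y^\#)+N(y).
\]
The \emph{structure group} $\gStr(J)$ consists of the linear bijections $g$ such that
$N\circ g=\nu(g)N$ for a scalar $\nu(g)$. It is connected and reductive of dimension $79$, and
the stabilizer of $1$ is $\gAut(J)$. For $g$ in $\gStr(J)$ there is $g^*$ in $\gStr(J)$ with
\begin{equation}\label{eq:cross}
gx\times gy=g^*(x\times y)\qquad\text{and}\qquad (g^*)^*=\nu(g)g.
\end{equation}
If $N(w)\ne0$, the \emph{isotope} $J_w$ is the Albert algebra on the same space with
identity $w$ and norm $N(w)^{-1}N$. It has the same structure group as $J$.

\subsection{Cubic subalgebras}
Let $L\subset J$ be a cubic \'etale subalgebra, let $f_1,f_2,f_3$ be the primitive
idempotents of $L\otimes F_s$, and let $V=L^\perp$. Over $F_s$ we identify $J$ with
the hermitian $3\times3$ matrices over the octonions, in such a way that the $f_i$ are the
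diagonal idempotents. Then $V=V_1\oplus V_2\oplus V_3$, each $V_i$ is a copy of the
octonions, and
\begin{equation}\label{eq:norm}
N\Bigl(\sum\xi_if_i+\sum x_i\Bigr)=\xi_1\xi_2\xi_3-\sum\xi_in(x_i)+b_n(x_1\star x_2,x_3)
\end{equation}
for $x_i\in V_i$. Here $n$ is the octonion norm, $b_n$ is its polar form, and
$x\star y=\bar x\bar y$ is the para-octonion composition. We always let
$\{i,j,k\}=\{1,2,3\}$.

Let $\gGa_L$ be the $F$-subgroup of $\gStr(J)$ that stabilizes each line $F_sf_i$. It
preserves $V$, which is defined by the equations $T(f_j\times f_k,x)=0$. It also preserves
the radical $F_sf_i+V_j+V_k$ of the quadratic form $x\mapsto T(f_i,x^\#)$, hence each $V_i$.
By \eqref{eq:norm}, an element $g$ of $\gGa_L$ is thus given by scalars $\lambda_i$ with
$gf_i=\lambda_if_i$ and maps $g_i$ of $V_i$ such that
\begin{equation}\label{eq:triple}
n(g_ix)=\lambda_j\lambda_k\,n(x),\qquad g_1(x)\star g_2(y)=\lambda_3\,g_3(x\star y),
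\end{equation}
and $\nu(g)=\lambda_1\lambda_2\lambda_3$. These are the triples of similarities
of \cite[\S4]{CKT}.

Let $\gT_L=R_{L/F}(\gGm)$. The map $\lambda(g)=g(1)=(\lambda_1,\lambda_2,\lambda_3)$ is
a homomorphism $\gGa_L\to\gT_L$. Its kernel $\gH_L$ is the group of automorphisms of
$J$ that fix $L$ pointwise. It is simply connected of type $\mathrm D_4$ and acts on the
$V_i$ by its three $8$-dimensional representations \cite[(35.7), (38.7)]{KMRT}.
There is a central embedding $\iota\colon\gT_L\to\gGa_L$ such that $\iota(s)$ acts on $V_i$ by $s_i$,
and
\[
\lambda\iota(s)=N_{L/F}(s)s^{-2}.
\]
The map $\lambda\iota$ is an isogeny, and $\iota$ identifies its kernel $\gmu$ with the
center of $\gH_L$. Hence we have an exact sequence
\begin{equation}\label{eq:exact}
1\to\gH_L\to\gGa_L\xrightarrow{\lambda}\gT_L\to1 .
\end{equation}
The group $\gGa_L$ is connected and reductive of dimension $31$, and
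$\gGa_L/\iota(\gT_L)$ is the adjoint group of $\gH_L$.

For $v=x_1+x_2+x_3\in V$, let
\[
\Delta(v)=m\,\bigl(N(v)^2-4m\bigr),\qquad\text{where } m=n(x_1)n(x_2)n(x_3).
\]
This is a nonzero polynomial on $V$, defined over $F$. By \eqref{eq:triple}, the
condition $\Delta(v)\neq0$ is invariant under $\gGa_L$.

\begin{lemma}\label{lem:nine}
If $\Delta(v)\ne0$, the subalgebra generated by $L$ and $v$ is isomorphic to
$\Sym(B,\tau)$ for some central simple algebra $B$ of degree $3$ over a quadratic \'etale
$F$-algebra $K$, with a unitary involution $\tau$.
\end{lemma}

\begin{proof}
The algebras $\Sym(B,\tau)$ are the forms of the Jordan algebra of $3\times3$ matrices
\cite[(37.12)]{KMRT}, so we may assume that $F$ is algebraically closed. The group
$\gSpin_8$ is transitive on the vectors of a given nonzero norm in $V_1$. The stabilizer
$\gSpin_7$ of such a vector is transitive on the vectors of a given nonzero norm in $V_2$.
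We may therefore assume that $x_1$ and $x_2$ are nonzero scalars. Then $\Delta(v)\ne0$ gives
$b_n(1,x_3)^2\ne4n(x_3)$, so $F[x_3]\simeq F\times F$. The subalgebra consists of the hermitian
matrices with entries in $F[x_3]$, and it is isomorphic to the Jordan algebra
$M_3(F)$.
\end{proof}

\subsection{Subalgebras of dimension $9$}\label{sec:nine}
Suppose that $J$ contains $J_1=\Sym(B,\tau)$, with $B$ and $K$ as in
Lemma~\ref{lem:nine}. Write $\kappa\mapsto\bar\kappa$ for the conjugation of $K$. By
\cite[(39.14), (39.18)]{KMRT}, $J$ is a Tits construction over $J_1$. This means that
$J=J_1\oplus B$ and that there are $u\in J_1$ and $\mu\in K^\times$ with $\Nrd(u)=\mu\bar\mu$ and
\[
N(x,y)=\Nrd(x)+\mu\Nrd(y)+\bar\mu\,\overline{\Nrd(y)}-\Trd\bigl(xyu\tau(y)\bigr).
\]
Let $\sigma$ be the unitary involution $z\mapsto u\tau(z)u^{-1}$. Viewing all groups as
$F$-groups, we put
\[
\gM=\bigl\{(c,b,q)\in\gGm\times\gGL_1(B)\times\gU(B,\sigma)\bigm|
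\Nrd(q)=\overline{\Nrd(b)}/\Nrd(b)\bigr\}.
\]
The projection $\gM\to\gGm\times\gGL_1(B)$ has kernel $\gSU(B,\sigma)$. As in \cite{GP} and
\cite{Th2}, we let $\gM$ act on $J$ by
\begin{equation}\label{eq:Phi}
\Phi(c,b,q)(x,y)=\bigl(c\,bx\tau(b),\;c\,\tau(b)^\#yq^{-1}\bigr),
\end{equation}
where $b^\#=\Nrd(b)b^{-1}$. Each of the four terms of $N(x,y)$ is multiplied by
$c^3\Nrd(b)\overline{\Nrd(b)}$, so $\Phi$ is a homomorphism $\gM\to\gStr(J)$. If $\Phi(c,b,q)=1$
over some commutative $F$-algebra, then $c\tau(b)=b^{-1}$ and $b$ is central. Thus the kernel
consists of the triples $\bigl((\kappa\bar\kappa)^{-1},\kappa,\bar\kappa/\kappa\bigr)$, and it is
isomorphic to $R_{K/F}(\gGm)$.

The following lemma is due to Merkurjev \cite{Me1}; we include a short proof.

\begin{lemma}\label{lem:unit}
The map $\gM\to\gGm\times\gGL_1(B)$ is onto on $E$-points for every field $E\supset F$.
\end{lemma}

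\begin{proof}
We may assume $E=F$. Choose $\omega\in K^\times$ with $\bar\omega=-\omega$. Consider the elements
$b\in B^\times$ for which the linear equation
\[
yb-\sigma(b)y=\omega\bigl(b+\sigma(b)\bigr)
\]
has a unique solution $y\in B$, and this solution makes $y+\omega$ invertible. They form an open
set, which contains $b=\omega$. For such $b$ we have $\sigma(y)=y$ by uniqueness, and
$(y-\omega)b=\sigma(b)(y+\omega)$. Hence $q=(y-\omega)(y+\omega)^{-1}$ is unitary, with reduced norm
$\overline{\Nrd(b)}/\Nrd(b)$. Since $F$ is infinite, every element of $B^\times$ is a
product of two elements of this open set.
\end{proof}

\section{From cubic subalgebras to the structure group}

We keep $J$ and $L$ as above, and compare $\gGa_L$ with $\gStr(J)$. Let
$X\subset\mathbb P(J)$ be the variety of lines spanned by vectors $e\neq0$ with $e^\#=0$. It
is the singular locus of $N=0$, so it is the same for all isotopes of $J$. It is a projective
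homogeneous variety of dimension $16$ under $\gStr(J)$.

\begin{defn}
A \emph{triangle} is a triple $p=(p_1,p_2,p_3)$ of geometric points of $X$, spanned by vectors
$e_1,e_2,e_3$ with $N(e_1+e_2+e_3)\ne0$. Triangles form an open subvariety
$\Omega\subset X^3$. We let $\Omega_L\subset R_{L/F}(X_L)$ be the corresponding twisted form: its
rational points are the triangles whose vertices the Galois group permutes as it permutes the $f_i$.
\end{defn}

The condition on the $e_i$ is independent of their choice, because
$N(\sum t_ie_i)=t_1t_2t_3N(\sum e_i)$. The lines spanned by the $f_i$ form a point
$f\in\Omega_L(F)$ with stabilizer $\gGa_L$. In particular $X$ has a point over $L$, so
$\Omega_L$ is rational of dimension $48$.

\begin{lemma}\label{lem:isot}
Let $p\in\Omega_L(F)$, let $e_i$ be vectors spanning the $p_i$ that are permuted by the Galois group,
and let $w=e_1+e_2+e_3$. Then the $e_i$ are the primitive idempotents of a subalgebra of
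$J_w$ isomorphic to $L$. Moreover, $\gStr(J)$ is geometrically transitive on $\Omega$.
\end{lemma}

\begin{proof}
We have $N(w+te_i)=(1+t)N(w)$, so $e_i$ has trace $1$ in $J_w$. Since its adjoint is zero, it is
idempotent. As $e_j+e_k=w-e_i$ is also idempotent, $e_j$ and $e_k$ are orthogonal. This
proves the first claim. Over a separably closed field there is an isomorphism $J\to J_w$ that maps $f_i$
to $e_i$, and it lies in $\gStr(J)$.
\end{proof}

\begin{lemma}\label{lem:SN}
Let $J_1=\Sym(B,\tau)\subset J$, and let $p,p'\in\Omega_L(F)$ have their vertices in
$J_1\otimes F_s$. There is a $K$-subspace $S\subset B$, of dimension $6$ over $F$ and containing
invertible elements, such that $\Phi(c,b,q)$ maps $p$ to $p'$ whenever $b$ lies in $S$. In
particular, $p'\in\gStr(J)(F)\cdot p$.

If $p'$ is obtained from $p$ by a cyclic permutation of order $3$, then $b^3$ is central for all $b$ in $S$.
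\end{lemma}

\begin{proof}
Let $B_s=B\otimes_FF_s$. The elements $b\in B_s$ such that $bp_iB_s\subset p_i'B_s$ for all $i$ form a
Galois-stable subspace, which descends to a $K$-subspace $S\subset B$. Identify $B_s$ with
$M_3\times M_3^{\mathrm{op}}$ and $J_1\otimes F_s$ with $M_3$. Then $b=(b_1,b_2)$ acts by
$bx\tau(b)=b_1xb_2$. The line $p_i$ is spanned by the product $a_ic_i$ of a column and a row. The
$a_i$ form a basis, and so do the $c_i$, because $\det\sum a_ic_i\ne0$. With similar notation for $p'$, the
conditions on $b$ are
\[
b_1a_i\in F_sa_i'\qquad\text{and}\qquad c_ib_2\in F_sc_i'\qquad\text{for }i=1,2,3.
\]
The assertions on $S$ follow at once. Since $F$ is infinite, $S$ contains an invertible element, which
lifts to $\gM(F)$ by Lemma~\ref{lem:unit}.
\end{proof}

Two triangles need not lie in a common subalgebra of dimension $9$, so we link them through a
third one. The resulting statement is a generic version of the Skolem--Noether theorem of \cite{GP}, in which the two
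copies of $L$ may lie in different isotopes.

\begin{prop}\label{prop:transit}
The generic point of $\Omega_L$ lies in the orbit of $f$ under the group of
$F(\Omega_L)$-points of $\gStr(J)$. Consequently,
\[
\gStr(J)\approx\gGa_L\times\Aff^{48}\qquad\text{and}\qquad
\gStr(J)/\gGm\approx(\gGa_L/\gGm)\times\Aff^{48}.
\]
\end{prop}

\begin{proof}
We first work over an algebraic closure. Let $W_i$ be the span of $f_j$, $f_k$ and $V_i$. For
$x=\xi_jf_j+\xi_kf_k+x_i\in W_i$ we have
\begin{equation}\label{eq:Wi}
x^\#=\bigl(\xi_j\xi_k-n(x_i)\bigr)f_i,
\end{equation}
so $X\cap\mathbb P(W_i)$ is a smooth quadric of dimension $8$. Say that a triangle $p$ is
\emph{inscribed} in $f$ if each $p_i$ is spanned by a vector $e_i\in W_i$, and the components $x_i\in V_i$
of these vectors satisfy $\Delta(x_1+x_2+x_3)\neq0$. The inscribed triangles form an open subset of a product of three
quadrics. It is not empty: the condition on $\Delta$ is clearly a nonempty open condition, and so is the condition of
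being a triangle, which holds for $(f_2,f_3,f_1)$. This set is stable under $\gGa_L$. By
Lemma~\ref{lem:isot} we may therefore transport the definition to an arbitrary triangle $h$ in place of $f$.
The variety
\[
Z=\{(h,p,p')\in\Omega^3\mid p\text{ and }p'\text{ are inscribed in }h\}
\]
is irreducible of dimension $48+24+24=\dim\Omega^2$.

For triangles $p$, $p'$ spanned by vectors $e_i$, $e_i'$, let $\varphi(p,p')$ be the triple of lines whose $i$-th
member is spanned by
\[
(e_j\times e_j')\times(e_k\times e_k'),
\]
provided that these vectors are nonzero. The map $\varphi$ commutes with permutations of the indices, and with
$\gStr(J)$ by \eqref{eq:cross}. If $p$ and $p'$ are inscribed in $f$, then \eqref{eq:Wi} shows that
$e_i\times e_i'$ is a multiple of $f_i$, which is nonzero in general. Since $f_j\times f_k=f_i$, we then have
$\varphi(p,p')=f$. Therefore $h=\varphi(p,p')$ on a dense open subset $Z^0$ of $Z$, stable under $\gStr(J)$. The projection
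$Z^0\to\Omega^2$ is injective, hence dominant. Its image contains a dense open set stable under
$\gStr(J)$, and this set meets $\{f\}\times\Omega$.

Now let $p$ be the generic point of $\Omega_L$ and $E=F(\Omega_L)$. By the above,
$h=\varphi(f,p)$ is a triangle in which $f$ and $p$ are inscribed. It lies in $\Omega_L(E)$, because $\varphi$ is
defined over $F$ and commutes with permutations. By Lemma~\ref{lem:isot} we may pass to an isotope of $J_E$ in which
$h$ is the triangle of a subalgebra $L'\simeq L\otimes E$. Choose vectors $e_i$ spanning the $p_i$ and permuted by the
Galois group, and let $v$ be the projection of $e_1+e_2+e_3$ on $L'^\perp$. Then $\Delta(v)\neq0$. By
Lemma~\ref{lem:nine}, $L'$ and $v$ generate a subalgebra $\Sym(B,\tau)$. After scalar extension this subalgebra contains
the idempotents of $L'$ and the three components of $v$, hence also the $e_i$. Lemma~\ref{lem:SN} shows that $h$ and $p$
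are in the same orbit of $\gStr(J)(E)$. The same argument applies to $h$ and $f$.

We thus obtain a rational map $s\colon\Omega_L\dashrightarrow\gStr(J)$ with $s(p)f=p$. The map
$(\gamma,p)\mapsto s(p)\gamma$ from $\gGa_L\times\Omega_L$ to $\gStr(J)$ is birational, with inverse
$g\mapsto(s(gf)^{-1}g,gf)$. It is compatible with multiplication by scalars.
\end{proof}

\section{The trialitarian coset}

In this section $L$ is \emph{cyclic}, that is, either a cyclic cubic field extension of $F$ or
$F\times F\times F$. The triangle $f'=(f_2,f_3,f_1)$ is then a rational point of $\Omega_L$, and we consider the
$F$-variety
\[
P=\{g\in\gStr(J)\mid gf=f'\}.
\]
Since $F$ is infinite, there is $v\in V$ with $\Delta(v)\ne0$. Lemmas~\ref{lem:nine} and \ref{lem:SN} then show
that $P$ has a rational point. Hence $P$ is a coset of $\gGa_L$, and $P\simeq\gGa_L$ as varieties.

\begin{example}
Suppose that \eqref{eq:norm} holds over $F$. The trilinear form $b_n(x_1\star x_2,x_3)$ is
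invariant under cyclic permutations, so the cyclic shift of the indices lies in $P$. Conjugation by the shift permutes
the similarities in \eqref{eq:triple} cyclically. On $\gGa_L/\iota(\gT_L)=\gPGO^+(n)$ it induces the
trialitarian automorphism $\rho_\star$ of \cite{CKT}, or its inverse. Thus $P/\iota(\gT_L)$ is a coset of outer
automorphisms of $\gPGO^+(n)$, whose elements of order $3$ correspond to symmetric compositions
\cite[\S5]{CKT}.
\end{example}

\begin{prop}\label{prop:cyclic}
If $L$ is cyclic, the variety $\gGa_L\times\Aff^8$ is rational.
\end{prop}

\begin{proof}
An element $g$ of $P$ permutes the lines $F_sf_i$ cyclically. Hence it preserves $V$, and $g^3$ acts on $L$ by a scalar
$z(g)$. We apply Lemma~\ref{lem:inc} to $P$, with $W=W'=V$ and
\[
\theta(g)=\bigl(g^3-z(g)\bigr)\big|_V .
\]
Let $E=F(V)$ and let $\eta$ be the generic vector of $V$. By Lemma~\ref{lem:nine}, $L$ and $\eta$ generate a
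subalgebra $J_1=\Sym(B,\tau)$ of $J_E$. Let $\gM$ and $\Phi$ be as in \S\ref{sec:nine}, and let $S\subset B$ be the
subspace given by Lemma~\ref{lem:SN} for the triangles $f$ and $f'$. Put
\[
M'=\{(c,b,q)\in\gM\mid b\in S\}\qquad\text{and}\qquad P_\eta=\Phi(M')\subset P_E .
\]

The variety $M'$ is a torsor under $\gSU(B,\sigma)$ over an open subset of $\gGm\times S$. This torsor is generically
trivial by Lemma~\ref{lem:unit}, and $\gSU(B,\sigma)$ has rank $2$. Therefore $M'$ is rational over $E$, of dimension
$1+6+8=15$. Since $S$ is a $K$-subspace, $M'\to P_\eta$ is a torsor under $\Ker\Phi=R_{K/E}(\gGm)$. Hence
$P_\eta$ has dimension $13$, and $P_\eta\times\Aff^2$ is rational over $E$. In the notation of Lemma~\ref{lem:inc},
\[
r=24+13-31=6 .
\]

Let $g=\Phi(c,b,q)$ be a point of $P_\eta$. As $b^3$ is central, \eqref{eq:Phi} shows that $g^3$ acts on $J_1$ by the
scalar $c^3b^3\tau(b^3)$. This scalar is $z(g)$, because $J_1$ contains $L$. Since $\eta\in J_1$, we get
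$\theta(g)\eta=0$.

On the summand $B$ of $J_E$, the map $g^3$ is $y\mapsto\kappa yq^{-3}$, where $\kappa$ is central and depends only on $c$ and $b$. Over an
algebraic closure, $\gU(B,\sigma)$ consists of the pairs $(q_1,q_1^{-1})$ in $M_3\times M_3^{\mathrm{op}}$. For fixed $c$ and
$b$, the only constraint on $q_1$ is its determinant. We may thus choose $q$ so that $z(g)$ is not an eigenvalue of $g^3$ on
$B$. Then $\Ker\theta(g)=V\cap J_1$ has dimension $6$.

Lemma~\ref{lem:inc} now shows that the function field of $P\times\Aff^8$ is that of $P_\eta\times\Aff^2$. The latter is
purely transcendental over $E$, hence over $F$.
\end{proof}

We now drop the assumption on $L$, using the following theorem of Thakur \cite{Th1}: \emph{every Albert division algebra has
an isotope that contains a cyclic cubic subfield.}

\begin{thm}\label{thm:Str}
For every Albert algebra $J$, the groups $\gStr(J)$ and $\gStr(J)/\gGm$ are rational. For every cubic \'etale subalgebra
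$L\subset J$, the group $\gGa_L$ is stably rational.
\end{thm}

\begin{proof}
If $J$ is not a division algebra, it contains $F\times F\times F$. By Thakur's theorem, some isotope of $J$ therefore contains a cyclic
cubic subalgebra $L_0$ in every case. By Proposition~\ref{prop:cyclic}, the varieties $\gGa_{L_0}\times\Aff^8$ and
$(\gGa_{L_0}/\gGm)\times\Aff^9$ are rational. Proposition~\ref{prop:transit}, applied to $L_0$ in this isotope, gives the first claim.
Applied to $L$, it gives the second.
\end{proof}

The groups of inner type $\mathrm E_6$ with trivial Tits algebras are exactly the groups $\Ker\nu$ (simply connected) and
$\gStr(J)/\gGm$ (adjoint), see \cite{Ga}. Theorem~\ref{thm:Str} thus covers all the adjoint ones.

\section{Spin groups and multipliers}

Let $L\subset J$ again be any cubic \'etale subalgebra. To pass from $\gGa_L$ to $\gH_L$, we determine the image of
$\lambda$ in \eqref{eq:exact} on rational points.

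By \cite[(40.2)]{KMRT} there is an octonion $F$-algebra $C$ with the following property: over every field $E\supset F$ such that $X(E)\neq\emptyset$,
the algebra $J_E$ is reduced with coordinate algebra $C_E$. We write $n_C$ for the norm of $C$.

\begin{lemma}\label{lem:ten}
Let $e\in J_E$ span a point of $X(E)$. Modulo its radical, the quadratic form $q_e(x)=T(e,x^\#)$ is similar to the
orthogonal sum of $(n_C)_E$ and a hyperbolic plane.
\end{lemma}

\begin{proof}
For a diagonal idempotent of a hermitian matrix algebra over $C_E$, the form is $\xi_2\xi_3-\gamma n_C(x_1)$ with $\gamma\in E^\times$. The
general case follows, since $\gStr(J)(E)$ is transitive on $X(E)$ and $q_{ge}(gx)=\nu(g)q_e(x)$.
\end{proof}

We need the norm principle of Gille \cite[Th\'eor\`eme~II.3.2]{Gi} (see also \cite{Me1}), in the following form.
\emph{Let $\gG'\to\gG$ be a central isogeny of connected reductive $F$-groups with kernel $\gmu$, let $\delta$ be the connecting map from points
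of $\gG$ to $H^1(\,\cdot\,,\gmu)$, and let $E/F$ be a finite separable extension. If $\gG$ is $R$-trivial, the corestriction
maps $\delta(\gG(E))$ into $\delta(\gG(F))$.}

\begin{prop}\label{prop:mult}
For every field $E\supset F$,
\[
\lambda\bigl(\gGa_L(E)\bigr)=\bigl\{c\,n_C(w)\bigm|c\in E^\times,\ w\in(C\otimes L\otimes E)^\times\bigr\}.
\]
\end{prop}

\begin{proof}
We may assume $E=F$. Let $L'$ be a simple factor of $L$. The projection $L\to L'$ corresponds to one of the idempotents $f_i$, which we call $e$; it lies in
$J\otimes L'$.

Let $g\in\gGa_L(F)$, and let $\lambda'$ be the component of $\lambda(g)$ in $L'$. Then $ge=\lambda'e$, so $g$ is a
similarity of $q_e$ with multiplier $\nu(g)/\lambda'$. By Lemma~\ref{lem:ten} and Witt cancellation, this is a multiplier of
$n_C$ over $L'$, hence a value of $n_C$ over $L'$. This holds for each $L'$, so $\lambda(g)\in\nu(g)\,n_C\bigl((C\otimes L)^\times\bigr)$.

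For the converse, note that the image of $\lambda$ is a group which contains $F^\times$. We claim that
\begin{equation}\label{eq:NP}
N_{M/F}\bigl(\lambda(\gGa_L(M))\bigr)\subset\lambda\bigl(\gGa_L(F)\bigr)
\end{equation}
for every finite separable extension $M/F$. Indeed, $\gGa_L$ is $R$-trivial by Theorem~\ref{thm:Str}, so the norm principle applies to
the isogeny $\gH_L\times\gT_L\to\gGa_L$. Its connecting map is $\partial\circ\lambda$, where $\partial$ is the connecting map of
$\lambda\iota\colon\gT_L\to\gT_L$. The map $\partial$ carries norms to corestrictions, and its kernel
$\lambda\iota(L^\times)$ lies in $\lambda(\gGa_L(F))$. This proves \eqref{eq:NP}.

It remains to treat an element $d\in L^\times$ whose component in $L'$ is a value of $n_C$ and whose other components
are $1$. This value is a norm $N_{M/L'}(m)$ from a field $M$ that splits $C$. We may take $M=L'$ if $C_{L'}$ is split, and a quadratic subfield of $C_{L'}$ otherwise.
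Writing $L\otimes M=M\times M'$, with the first factor given by $L\to L'\subset M$, we have $d=N_{M/F}(m,1)$. By \eqref{eq:NP}, it suffices to
show that $\lambda$ is onto on $M$-points.

Over $M$, the nonsingular part of $q_e$ is hyperbolic of dimension $10$ by Lemma~\ref{lem:ten}. The space $V_i$ attached to $e=f_i$ is defined over $M$
and is a nonsingular subspace of dimension $8$ for $q_e$, so its Witt index is at least $3$. The group $\gH_L$ is isogenous over $M$ to the special
orthogonal group of this space, hence is quasi-split. Being simply connected, it has a quasi-trivial maximal torus $\gT_0$ over $M$. The exact sequence
\[
1\to\gT_0\to\gT_0\cdot\iota(\gT_L)\xrightarrow{\lambda}\gT_L\to1
\]
and Hilbert's Theorem~90 give the required surjectivity.
\end{proof}

\begin{thm}\label{thm:D4}
The group $\gH_L$ and its adjoint group are stably rational. Hence so is every simply connected or adjoint group of type
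$\mathrm D_4$ with trivial Tits algebras.
\end{thm}

\begin{proof}
For the adjoint group $\gGa_L/\iota(\gT_L)$, this follows from Theorem~\ref{thm:Str} and Hilbert's Theorem~90. To deal with $\gH_L$, let $Z$ be
the rational variety of pairs $(c,w)$, with $c$ in $\gGm$ and $w$ invertible in $C\otimes L$. Let
\[
Y=\{(g,c,w)\in\gGa_L\times Z\mid\lambda(g)=c\,n_C(w)\}.
\]
The map $Y\to Z$ is a torsor under $\gH_L$. It has a point over $F(Z)$ by Proposition~\ref{prop:mult}, so $Y\approx\gH_L\times Z$.

By the same proposition, the generic fiber of $Y\to\gGa_L$ has a rational point $(c_0,w_0)$. The map $(c,w)\mapsto ww_0^{-1}$ identifies this
fiber with the extension to $F(\gGa_L)$ of the variety
\[
Z_1=\{w\in C\otimes L\mid n_C(w)\in\gGm\}.
\]
It therefore suffices to prove that $Z_1$ is stably rational. Consider
\[
Z_2=\{(a,w)\in C\times Z_1\mid n_C(a)=n_C(w)\}.
\]
The map $(a,w)\mapsto(a,a^{-1}w)$ identifies $Z_2$ with the product of $C^\times$ and the Weil restriction from $L$ of the quadric $n_C=1$.
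Thus $Z_2$ is rational. The projection $Z_2\to Z_1$ is smooth and onto, so $Z_1$ is integral. The generic fiber of this projection is an affine quadric $n_C(a)=c$, which has the
point $w$ over $L\otimes F(Z_1)$. This algebra has a factor of odd degree. By Springer's theorem on odd degree extensions, the quadric has a rational point, so it is rational.
Hence $Z_1\times\Aff^7\approx Z_2$, as required.

Finally, a simply connected group of type $\mathrm D_4$ with trivial Tits algebras is obtained from $\gSpin_8$ by twisting with a cocycle in
$\gSpin_8\rtimes\mathfrak S_3$. This is the automorphism group of the pair formed by the split Albert algebra and its diagonal subalgebra
\cite[(38.7)]{KMRT}. So the group is $\gH_L$ for some pair $(J,L)$.
\end{proof}

\section{Groups of exceptional type}

\subsection{Type $\mathrm F_4$}

\begin{thm}\label{thm:F4}
Every algebraic group of type $\mathrm F_4$ over a field of characteristic different from $2$ and $3$ is stably rational. In
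particular, it is $R$-trivial.
\end{thm}

\begin{proof}
The group is $\gAut(J)$ for an Albert algebra $J$. We apply Lemma~\ref{lem:inc} with $P=\gAut(J)$, $W=W'=J$ and $\theta(g)=g-1$. The generic element
$\eta$ generates a cubic \'etale subalgebra $L$ of $J_{F(J)}$, and we take $P_\eta=\gH_L$. Then
\[
r=27+28-52=3 .
\]
The weights of $\gH_L$ on $V$ are nonzero, so a general element of a maximal torus of $\gH_L$ has fixed space $L$, of dimension
$3$. By Lemma~\ref{lem:inc}, the function field of $\gAut(J)\times\Aff^3$ is the function field of $\gH_L$ over $F(J)$. The group $\gH_L$ is
stably rational over $F(J)$ by Theorem~\ref{thm:D4}, and $F(J)$ is purely transcendental over $F$.
\end{proof}

\subsection{Type $\mathrm E$}

\begin{thm}\label{thm:E6}
Every simply connected group of inner type $\mathrm E_6$ with trivial Tits algebras is stably rational.
\end{thm}

\begin{proof}
The group is $\gG=\Ker\nu\subset\gStr(J)$ for some $J$. For $u$ in the open set $J^\times$ of invertible elements, the operator $U_u$ lies in $\gStr(J)$ and has
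multiplier $N(u)^2$. Hence $N(u)^{-1}U_u^2$ has multiplier $N(u)$. The variety of pairs $(g,u)$ with $\nu(g)=N(u)$ is therefore isomorphic to
$\gG\times J^\times$. Through $(g,u)\mapsto(g,g^{-1}u)$ it is also isomorphic to $\gStr(J)\times J^1$, where $J^1$ is the hypersurface $N=1$.

By Theorem~\ref{thm:Str}, it suffices to see that $J^1$ is stably rational. Apply Lemma~\ref{lem:inc} with $P=J^1$, $W=J$ and
$\theta(u)x=1\wedge u\wedge u^2\wedge x$. For $P_\eta$ take the norm one torus of the cubic algebra generated by $\eta$, which is rational of dimension $2$. Then
$r=27+2-26=3$, and $\Ker\theta(u)$ has dimension $3$ whenever $u$ generates this cubic algebra.
\end{proof}

The groups in our last statement were shown to be $R$-trivial in \cite{ACP1} and \cite{Th2}.

\begin{cor}
The groups with Tits index $\mathrm E_{7,1}^{78}$ or $\mathrm E_{8,2}^{78}$ are rational.
\end{cor}

\begin{proof}
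By the Bruhat decomposition, such a group is birational to the product of an affine space and a Levi subgroup of a minimal parabolic subgroup. The center
of this Levi subgroup is a split torus, because the root lattice of $\mathrm E_6$ is a direct summand of the weight lattices of $\mathrm E_7$ and $\mathrm E_8$. The quotient by the center is adjoint of inner type $\mathrm E_6$ with
trivial Tits algebras, see \cite[\S8.1]{ACP1}. It is rational by Theorem~\ref{thm:Str}.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[ACP1]{ACP1} S.~Alsaody, V.~Chernousov, A.~Pianzola, \emph{On the Tits--Weiss conjecture and the Kneser--Tits
conjecture for $\mathrm E^{78}_{7,1}$ and $\mathrm E^{78}_{8,2}$} (with an appendix by R.~M.~Weiss), Forum Math. Sigma \textbf{9} (2021), e75.

\bibitem[ACP2]{ACP2} S.~Alsaody, V.~Chernousov, A.~Pianzola, \emph{$R$-triviality of groups of type $\mathrm F_4$ arising from the first
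Tits construction}, arXiv:1911.12910.

\bibitem[Bo]{Bo} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[CKT]{CKT} V.~Chernousov, M.-A.~Knus, J.-P.~Tignol, \emph{Conjugacy classes of trialitarian automorphisms and symmetric
compositions}, J. Ramanujan Math. Soc. \textbf{27} (2012).

\bibitem[CP]{CP} V.~Chernousov, V.~Platonov, \emph{The rationality problem for semisimple group varieties}, J. Reine Angew. Math.
\textbf{504} (1998), 1--28.

\bibitem[Ga]{Ga} R.~S.~Garibaldi, \emph{Structurable algebras and groups of type $E_6$ and $E_7$}, J. Algebra \textbf{236} (2001),
651--691.

\bibitem[GP]{GP} S.~Garibaldi, H.~P.~Petersson, \emph{Outer automorphisms of algebraic groups and a Skolem--Noether theorem for Albert
algebras}, Doc. Math. \textbf{21} (2016), 917--954.

\bibitem[Gi]{Gi} P.~Gille, \emph{La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math.
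IH\'ES \textbf{86} (1997), 199--235.

\bibitem[KMRT]{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost, J.-P.~Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem[Me1]{Me1} A.~Merkurjev, \emph{The norm principle for algebraic groups}, St. Petersburg Math. J. \textbf{7} (1996), 243--264.

\bibitem[Me2]{Me2} A.~Merkurjev, \emph{$R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ.
Math. IH\'ES \textbf{84} (1996), 189--213.

\bibitem[SV]{SV} T.~A.~Springer, F.~D.~Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem[Th1]{Th1} M.~Thakur, \emph{The cyclicity problem for Albert algebras}, Israel J. Math. \textbf{241} (2021).

\bibitem[Th2]{Th2} M.~Thakur, \emph{Albert algebras and the Tits--Weiss conjecture}, arXiv:1911.04976.

\bibitem[Th3]{Th3} M.~Thakur, \emph{On $R$-triviality of $F_4$-II}, arXiv:2001.09749.

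\bibitem[Vo]{Vo} V.~E.~Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}, Amer. Math. Soc., 1998.

\end{thebibliography}

\end{document}
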